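\documentclass{article}
\usepackage{amsmath,amssymb}
\def\cA{{\cal A}}
\def\cM{{\cal M}}
\def\cF{{\cal F}}
\def\cO{{\cal O}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Tr{\text{\rm Tr}}
\def\Rep{\text{\rm Rep}}
\def\Hilb{\text{\rm Hilb}}

\begin{document}

\title{Equiangular lines and embeddings of the representation category of quantum $SU(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study embeddings into the Hilbert spaces of the representation categories of $SU_q(3)$ and $PSU_q(3)$, and show that this embedding problem contains Zauner's problem on complex equiangular lines. If $N=q^2+1+q^{-2}$ is an integer, systems of $N^2$ equiangular lines in $\C^N$ correspond bijectively to an explicit class of embeddings of $\Rep(PSU_q(3))$. The associated compact quantum group is the quantum symmetry group of the lines. It is of Kac type and, for $N\geq4$, its von Neumann algebra is a $II_1$ factor with property (T).

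Lines with an additional symmetry give embeddings of $\Rep(SU_q(3))$ itself. In dimension $7$ we obtain an explicit compact quantum group of Kac type monoidally equivalent to $SU_q(3)$, with $q=\sqrt2-1$. It follows that the dual of this $SU_q(3)$, although amenable and torsion free, does not satisfy the strong Baum--Connes conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

An embedding of a tensor $C^*$--category with conjugates into the Hilbert spaces makes it the representation category of a compact quantum group \cite{W}. A category may have many embeddings or none, and it is usually hard to decide which. Pinzari and Roberts \cite{PR} approached this problem by comparing a given category with one that is already embedded. The comparison produces an ergodic action of a compact quantum group, and the category is realized by bimodules over the ergodic algebra.

Their basic embedded category is the Temperley--Lieb category $\Rep(SU_q(2))$, whose embeddings are completely known and yield the quantum groups $A_o(F)$ \cite{BDV}. Some of these embeddings are of {\it Kac type}: they send each object to a Hilbert space whose dimension is the intrinsic dimension of the object, the largest value possible. These give the free orthogonal quantum groups with a tracial Haar state.

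Much less is known in higher rank. For $q\neq1$ the category $\Rep(SU_q(3))$ is rigid in several senses. Every braided tensor functor defined on it is full \cite{PR2}, and it has property (T) \cite{Arano, PV}. Its fibre functors of dimension $3$ were classified by Ohn \cite{Ohn}. Gurevich's gluing of Hecke symmetries \cite{Gurevich} gives larger ones, but these pass through the subgroup $U_q(2)$. In the unitary case their dimension is therefore at most $q+q^{-1}+1$, whereas Kac type requires $q^2+1+q^{-2}$. Triangle presentations give further fibre functors in positive characteristic \cite{CJ}, but in characteristic zero they lead to different categories \cite{VV}. The only earlier embedding of Kac type we know for a deformed simple group of higher rank is a sporadic one in type $B_2$. It comes from the Higman--Sims graph, and is due to Jaeger and Kuperberg \cite{Jaeger, K2}.

The aim of this paper is to construct embeddings of Kac type in type $A_2$. They come from a well known problem in geometry. A {\it SIC} in $\C^N$ is a system of $N^2$ equiangular lines, the largest number possible. Zauner conjectured that SICs exist in every dimension \cite{Zauner}, see also \cite{RBSC}. Exact solutions have been published for all $N\leq21$ and for many larger $N$ \cite{ACFW}, and a construction for all $N$, conditional on conjectures in number theory, was given in \cite{AFK}.

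We show that every SIC in $\C^N$ defines an embedding of Kac type of $\Rep(PSU_q(3))$, where $q^2+1+q^{-2}=N$, and we characterize the embeddings that arise, Theorem 3.1. No group covariance of the SIC is assumed. Zauner's problem is thus equivalent to an embedding problem. Note that
$$q^{-2}=\tfrac12\big(N-1+\sqrt{(N+1)(N-3)}\big)$$
is the quadratic unit that governs the arithmetic of SICs \cite{AFMY}. Here it appears as a deformation parameter.

The quantum group of the embedding is the quantum symmetry group of the SIC, Theorem 3.2. So, although a SIC has only finitely many symmetries, it always has an infinite quantum symmetry group, whose representation category depends only on $N$. SICs with a suitable symmetry of order three give embeddings of the whole of $\Rep(SU_q(3))$, and for $N=7$ the necessary identities can be checked by hand, Theorem 3.3. For $N\geq4$ all these quantum groups give $II_1$ factors with property (T), Theorem 3.4.

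We then obtain a result on $SU_q(3)$ itself. Amenable groups satisfy the strong Baum--Connes conjecture \cite{HK}, and so do the duals of $SU(3)$ \cite{MN} and of $SU_q(2)$ \cite{Voigt}. For the dual of $SU_q(3)$, Voigt and Yuncken proved the conjecture with trivial coefficients \cite{VY}, and as far as we know the strong form was undecided. We show that it is false for $q=\sqrt2-1$, Theorem 3.5.

Our tools are Kuperberg's webs \cite{K1} and Ocneanu's cell systems \cite{Ocneanu, EP}, the latter having been studied mainly for $N\leq3$. The idea of reading web relations as the defining identities of an extremal configuration goes back to \cite{K2}. What is new is that the cell equations on a suitable graph are exactly the SIC equations. We do not construct any new SIC, so the values of $q$ covered are those for which a SIC exists.

The paper is organized as follows. Sect.\ 2 fixes notation and Sect.\ 3 states the results. In Sect.\ 4 we explain how webs are used to construct tensor functors. Sect.\ 5 establishes the correspondence between SICs and embeddings, and Sect.\ 6 treats $\Rep(SU_q(3))$. Sect.\ 7 contains the analytic consequences. The computations in dimension $7$ are in an appendix.

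\section{Notation and Preliminaries}

\noindent{\it 2.1. Embeddings.} We use the notation of \cite{LR, PR}. Thus $(u,u')$ is a space of arrows, $\iota$ is the tensor unit and $d(u)$ is the intrinsic dimension. We often omit the sign $\otimes$ between objects. Our categories have subobjects and direct sums. A {\it tensor functor} is a $^*$--functor preserving tensor products up to coherent unitaries, which we suppress. Two tensor functors are equivalent if there is a monoidal unitary natural transformation between them.

An {\it embedding} is a tensor functor $F$ into the finite dimensional Hilbert spaces. It satisfies $\dim F(u)\leq d(u)$, and we say it is of {\it Kac type} if equality holds for all $u$. This means that the compact quantum group $G$ defined by $F$ has a tracial Haar state $h$ \cite{NT}. We write $\cO(G)$, $C_u(G)$, $C_r(G)$ and $L^\infty(G)$ for its Hopf $^*$--algebra and its universal, reduced and von Neumann completions, and $\hat G$ for its dual.
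\medskip

\noindent{\it 2.2. Quantum $SU(3)$.} Throughout, $N\geq3$ is an integer and $0<q\leq1$ is determined by
$$N=q^2+1+q^{-2}.\qquad\text{We set}\quad [2]:=q+q^{-1}=\sqrt{N+1}.$$
Let $\cA_q=\Rep(SU_q(3))$ and let $v$ be the fundamental representation, so that $d(v)=N$. The fusion rules are those of $SU(3)$. If $q<1$, the intrinsic dimension of a non-trivial irreducible is strictly larger than the dimension of the corresponding representation of $SU(3)$. The category is graded by $\Z/3$, with $v$ of degree $1$. Its part of degree zero is $\cA_q^0=\Rep(PSU_q(3))$, and every irreducible of $\cA_q^0$ is contained in a power of $v\bar v$.

Let $R\in(\iota,\bar vv)$, $\bar R\in(\iota,v\bar v)$ be a standard solution of the conjugate equations. The objects $B_1=v\bar v$ and $B_2=\bar vv$ of $\cA_q^0$ are algebras, with multiplications
$$m_1=1_v\otimes R^*\otimes1_{\bar v},\qquad m_2=1_{\bar v}\otimes\bar R^*\otimes1_v$$
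and units $\bar R$ and $R$ respectively. We have $m_im_i^*=N$ and $\|R\|^2=\|\bar R\|^2=N$. An embedding takes each $B_i$ to a finite dimensional $C^*$--algebra whose inner product is given by a faithful positive functional, see \cite{NY}.
\medskip

\noindent{\it 2.3. Equiangular lines.} A {\it SIC} is a family $\Psi$ of rank one orthogonal projections $\Pi_1,\dots,\Pi_{N^2}\in M_N(\C)$ such that $\Tr(\Pi_s\Pi_t)=1/(N+1)$ for $s\neq t$. Two SICs are equivalent if they differ by a unitary conjugation and a relabelling.

Give $M_N(\C)$ the inner product $\Tr(A^*B)$. Let $(f_s)$ be the standard basis of $\C^{N^2}$, put $\eta=N^{-1/2}\sum_s f_s$, and define
$$L:\C^{N^2}\to M_N(\C),\qquad Lf_s=[2]N^{-1/2}\,\Pi_s.$$
The SIC condition says that
$$L^*L=1+\eta\eta^*.\eqno(2.1)$$
In particular $L$ is invertible. Since $L^*I=[2]\eta$ and $L^*L\eta=[2]^2\eta$, we get $L\eta=[2]I$. Consequently
$$\sum_s\Pi_s=NI,\qquad LL^*(A)=A+\Tr(A)I.\eqno(2.2)$$

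Let $\omega=e^{2\pi i/N}$. A unit vector $\psi\in\ell^2(\Z/N)$ is a {\it fiducial vector} if
$$\Big|\sum_k\omega^{bk}\,\psi(k)\overline{\psi(k+a)}\Big|^2=\frac1{N+1}\qquad\text{for all }(a,b)\neq(0,0).\eqno(2.3)$$
This means that the orbit of $\psi$ under the Heisenberg group is a SIC.
\medskip

\noindent{\it 2.4. The strong Baum--Connes conjecture.} Let $G$ be a compact quantum group with torsion free dual. The strong Baum--Connes conjecture for $\hat G$ asserts that $KK^G$ is generated, as a localizing subcategory, by the $C^*$--algebras with trivial action. We need two facts from \cite[Sect.\ 8, 9]{Voigt}.
\begin{description}
\item{\rm a)} If $\Rep(G)$ and $\Rep(G')$ are equivalent tensor $C^*$--categories, the conjecture holds for $\hat G$ if and only if it holds for $\hat G'$.
\item{\rm b)} If the conjecture holds for $\hat G$, the quotient map $C_u(G)\to C_r(G)$ is an isomorphism in $K$--theory.
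\end{description}
Fact b) is the argument by which $K$--amenability is derived there. Under Baaj--Skandalis duality the generators become induced algebras, whose full and reduced crossed products coincide.

The dual of $SU_q(3)$ is amenable \cite{NT} and torsion free \cite{Goffeng}. Torsion freeness depends only on the representation category \cite{ADC}.

\section{Main results}

We collect the statements here and prove them in Sections 5--7. The first identifies SICs with a class of embeddings.
\medskip

\noindent{\bf 3.1. Theorem} {\sl Every SIC $\Psi$ in $\C^N$ defines an embedding $F_\Psi$ of $\Rep(PSU_q(3))$ of Kac type. The map $\Psi\mapsto F_\Psi$ induces a bijection between
\begin{description}
\item{\rm a)} equivalence classes of SICs in $\C^N$, and
\item{\rm b)} equivalence classes of embeddings $F$ of $\Rep(PSU_q(3))$ such that the algebra $F(v\bar v)$ is commutative and $F(\bar vv)$ is a full matrix algebra.
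\end{description}}\medskip

Recall that a magic unitary is a square matrix of projections whose rows and columns sum to the identity. The projections of a SIC form a basis of $M_N(\C)$, so the following makes sense.
\medskip

\noindent{\it Definition} The {\it quantum symmetry group} $G_\Psi$ of a SIC $\Psi$ is given by the universal $C^*$--algebra generated by the entries of an $N^2\times N^2$ magic unitary $(p_{st})$ such that the linear map
$$\beta:\Pi_t\mapsto\sum_s\Pi_s\otimes p_{st}$$
is multiplicative on $M_N(\C)$. The coproduct is $\Delta(p_{st})=\sum_kp_{sk}\otimes p_{kt}$.
\medskip

The characters of this $C^*$--algebra are the permutations of the lines induced by unitaries of $\C^N$.
\medskip

\noindent{\bf 3.2. Theorem} {\sl $G_\Psi$ is the compact quantum group defined by $F_\Psi$. Hence, for every SIC $\Psi$ in $\C^N$,
$$\Rep(G_\Psi)\simeq\Rep(PSU_q(3))$$
as tensor $C^*$--categories.}\medskip

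We next pass from $PSU_q(3)$ to $SU_q(3)$.
\medskip

\noindent{\bf 3.3. Theorem} {\sl Let $r\in\Z/N$ satisfy $1+r+r^2=0$, and let $\psi$ be a fiducial vector with $\psi(rk)=\psi(k)$ for all $k$. Put
$$T=[2]^{1/2}\sum_{x+y+z=0}\psi(y-rx)\,e_x\otimes e_y\otimes e_z\in(\C^N)^{\otimes3}.$$
Then the universal compact quantum group $G$ with a unitary representation $u$ on $\C^N$ such that $u^{\otimes3}$ fixes $T$ is of Kac type, and $\Rep(G)\simeq\Rep(SU_q(3))$.

The hypotheses are satisfied for $N=7$, $r=2$. Hence $\Rep(SU_q(3))$ has an embedding of Kac type for $q=\sqrt2-1$.}\medskip

\noindent{\it Remark} An embedding is the spectral functor of an ergodic action \cite{BDV, PR}. So these theorems give ergodic actions of $PSU_q(3)$ and $SU_q(3)$ in which the multiplicity of every irreducible equals its quantum dimension. This is the largest value allowed by Boca's bound \cite{Boca}.
\medskip

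\noindent{\bf 3.4. Theorem} {\sl Let $N\geq4$, and let $G$ be the quantum group defined by an embedding of Kac type of $\cA_q$ or of $\cA_q^0$. Then $\hat G$ has property (T), and $L^\infty(G)$ is a $II_1$ factor with property (T).

In the case of $\cA_q$, the spectrum in $C_u(G)$ of the character of $v$ is contained in
$$\{z:z^3=N^3\}\cup\{z:|z|\leq1+\sqrt{N+1}\}.$$}\medskip

\noindent{\bf 3.5. Theorem} {\sl If $q<1$ and $\cA_q$ has an embedding of Kac type, the strong Baum--Connes conjecture fails for the dual of $SU_q(3)$. In particular, it fails for $q=\sqrt2-1$.}\medskip

Thus the Higson--Kasparov theorem, in its strong form, does not extend to the duals of the Drinfeld--Jimbo deformations.

\section{Tensor functors from webs}

\noindent{\it 4.1. The web relations.} Let $\cM$ be a tensor $C^*$--category, whose tensor unit may be reducible. Suppose given objects $x$, $\bar x$ and arrows $R\in(\iota,\bar xx)$, $\bar R\in(\iota,x\bar x)$, $T\in(\iota,x^3)$. Define
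$$t=(R^*\otimes1_{x^2})\circ(1_{\bar x}\otimes T)\in(\bar x,x^2),$$
$$H=(1_{\bar xx}\otimes\bar R^*)\circ(1_{\bar x}\otimes tt^*\otimes1_{\bar x})\circ(R\otimes1_{x\bar x})\in(x\bar x,\bar xx).$$
We call $(x,\bar x,R,\bar R,T)$ an {\it $A_2$--system} if $R,\bar R$ solve the conjugate equations and
$$R^*R=\bar R^*\bar R=N1_\iota,\eqno(4.1)$$
$$(R^*\otimes1_{x^3})\circ(1_{\bar x}\otimes T\otimes1_x)\circ R=T,\eqno(4.2)$$
$$t^*t=[2]\,1_{\bar x},\eqno(4.3)$$
$$H^*H=1_{x\bar x}+\bar R\bar R^*.\eqno(4.4)$$

Draw $R,\bar R$ as oriented arcs and $T,T^*$ as trivalent sources and sinks. A diagram built from these is a {\it web}. By the conjugate equations and (4.2), the arrow defined by a web depends only on its planar isotopy class. Relations (4.1), (4.3) and (4.4) respectively remove a circle, a bigon and a square. The arrow $H$ is the web shaped like that letter.

Kuperberg \cite{K1} showed that these relations hold in $\cA_q$, with $x=v$ and $T$ a multiple of the quantum determinant. (His bigon has the value $-[2]$. Changing the sign of one of the two vertices removes this sign and leaves the square relation unchanged.) Moreover the quantum determinant generates $\cA_q$ \cite{W}, so webs span the arrows between words in $v$ and $\bar v$. The following consequence is well known. We include the proof because the unit of $\cM$ may be reducible.
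\medskip

\noindent{\bf 4.1. Proposition} {\sl Every $A_2$--system in $\cM$ is the image of the system of $\cA_q$ under a tensor functor $\cA_q\to\cM$.}\medskip

\noindent{\it Proof} A closed web evaluates to a scalar that does not depend on the $A_2$--system. Indeed, an innermost connected component is either a circle or a bipartite trivalent plane graph. In the second case Euler's formula gives at least three faces with at most four sides, so there is a bounded bigon or square. Applying (4.1), (4.3) or (4.4) simplifies the web, and we conclude by induction.

Now let $f$ be a linear combination of webs between two words. In any $A_2$--system, closing up $f^*f$ gives $Z^*Z$, where $Z$ is obtained from $f$ by bending its source strands. By the conjugate equations, $Z=0$ if and only if $f=0$. Hence $f$ vanishes in $\cA_q$ if and only if it vanishes in $\cM$. Since webs span, we get a tensor $^*$--functor on words in $v,\bar v$. It extends to subobjects and direct sums.
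\medskip

\noindent{\it 4.2. Generators in degree zero.} In $\cA_q$, the arrow $H$ lies in $(B_1,B_2)$. It is invertible, by (4.4) and since $B_1\simeq B_2$. Removing a bigon gives
$$H\bar R=[2]R,\qquad H^*R=[2]\bar R,\qquad m_2\circ(H\otimes H)\circ m_1^*=[2]H.\eqno(4.5)$$

\noindent{\bf 4.2. Lemma} {\sl The arrows between words in $B_1$ and $B_2$ are generated by $m_1$, $\bar R$, $m_2$, $R$ and $H$ under composition, tensor products, adjoints and linear combinations.}\medskip

\noindent{\it Proof} It suffices to consider a web without closed components. Colour its regions by $\Z/3$, so that the leftmost region has colour $0$ and the colour increases by $1$ on crossing a strand $v$ from left to right. Along the boundary, the region inside a letter $B_i$ has colour $i$ and the other regions have colour $0$.

Every vertex lies on exactly one edge separating the colours $1$ and $2$, and no such edge reaches the boundary. These edges therefore pair off the vertices. After an isotopy, a neighbourhood of each of them is a copy of $H$.

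Outside these neighbourhoods we are left with disjoint planar surfaces of colour $1$ or $2$, on a background of colour $0$. A surface of colour $i$ is the thickening of a plane graph with vertices of valence one or three. It is thus composed of the unit and multiplication of $B_i$ and their adjoints.
\medskip

\noindent{\it 4.3. Cell systems.} Consider a finite oriented graph with vertex set $J$ and positive weights $w_i$ such that
$$\sum_{e:i\to j}w_j=Nw_i\quad\text{for each }i,\qquad\sum_{e:i\to j}w_i=Nw_j\quad\text{for each }j.\eqno(4.6)$$
Let $\Hilb_J$ be the category of finite dimensional Hilbert spaces graded by $J\times J$, with $(XY)_{ik}=\bigoplus_jX_{ij}\otimes Y_{jk}$. Let $x$ be the object with orthonormal basis the edges $e$, and $\bar x$ the object with orthonormal basis the reversed edges $\bar e$.

Let $W(e,f,g)$ be a function on closed paths of length three, invariant under cyclic permutations. Summing over all edges $e:i\to j$, and in the last formula also over $f$ and $g$, put
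$$R=\sum\Big(\frac{w_i}{w_j}\Big)^{1/2}\bar e\otimes e,\qquad\bar R=\sum\Big(\frac{w_j}{w_i}\Big)^{1/2}e\otimes\bar e,$$
$$T=\sum\frac{W(e,f,g)}{w_i}\,e\otimes f\otimes g.$$
The conjugate equations hold, (4.1) follows from (4.6), and (4.2) from the cyclic invariance of $W$. We have
$$t(\bar e)=(w_iw_j)^{-1/2}\sum_{f,g}W(e,f,g)\,f\otimes g.$$
Hence (4.3) says that, for $e,e':i\to j$,
$$\sum_{f,g}W(e,f,g)\overline{W(e',f,g)}=[2]\,w_iw_j\,\delta_{ee'}.\eqno(4.7)$$
Finally, for $g:k\to i$ and $g':k'\to i$, the definition of $H$ gives
$$H(g'\otimes\bar g)=\sum_{e,f,f'}\frac{W(e,f,g)\overline{W(e,f',g')}}{(w_iw_jw_kw_{k'})^{1/2}}\;\bar f'\otimes f,\eqno(4.8)$$
where the sum is over all $j$ and all $e:i\to j$, $f:j\to k$, $f':j\to k'$. So $W$ defines an $A_2$--system precisely when (4.7) holds and the operator (4.8) satisfies (4.4). These are Ocneanu's cell equations \cite{Ocneanu, EP}.

\section{The embedding associated with a SIC}

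\noindent{\it 5.1. The graph.} Let $\Gamma_N$ have vertices $a$, $b_1,\dots,b_{N^2}$, $c$ and edges
$$\alpha_s:a\to b_s,\qquad\beta_s:b_s\to c,\qquad\gamma_m:c\to a,$$
where $1\leq s\leq N^2$ and $1\leq m\leq N$. The weights $w_a=w_c=N$, $w_{b_s}=1$ satisfy (4.6). For $N=3$, this is the McKay graph of the Heisenberg subgroup of order $27$ of $SU(3)$.

The closed paths of length three are the $(\alpha_s,\beta_s,\gamma_m)$ and their cyclic permutations, so $W$ amounts to $N^2$ vectors in $\C^N$. Given a SIC $\Psi$, choose a unit vector $\psi_s$ in the range of each $\Pi_s$ and set
$$W(\alpha_s,\beta_s,\gamma_m)=([2]N)^{1/2}\,\overline{\psi_s(m)}.$$

\noindent{\bf 5.1. Proposition} {\sl $W$ defines an $A_2$--system in $\Hilb_J$, where $J$ is the vertex set of $\Gamma_N$.}\medskip

\noindent{\it Proof} For the edges $\alpha_s$ and $\beta_s$, equation (4.7) says that $\|\psi_s\|=1$. For the edges $\gamma_m$, it says that $\sum_s\Pi_s=NI$, which is part of (2.2).

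The nonzero components of $x\bar x$ have degree $(b_{s'},b_s)$, $(a,a)$ or $(c,c)$. We check (4.4) on each of them, using (4.8).

The component $(b_{s'},b_s)$ is spanned by $\beta_{s'}\otimes\bar\beta_s$, and
$$H(\beta_{s'}\otimes\bar\beta_s)=[2]\,\langle\psi_s,\psi_{s'}\rangle\;\bar\alpha_{s'}\otimes\alpha_s.$$
There $\bar R\bar R^*$ is the scalar $N\delta_{ss'}$. So (4.4) reads $(N+1)|\langle\psi_s,\psi_{s'}\rangle|^2=1+N\delta_{ss'}$, which is the SIC condition.

On the component $(a,a)$,
$$H(\alpha_s\otimes\bar\alpha_s)=[2]N^{-1/2}\sum_{m,m'}\psi_s(m')\overline{\psi_s(m)}\;\bar\gamma_{m'}\otimes\gamma_m.$$
Identify $\alpha_s\otimes\bar\alpha_s$ with $f_s$, and $\bar\gamma_{m'}\otimes\gamma_m$ with the matrix unit $e_{m'm}$. Then $H=L$ and $\bar R=\eta$, so (4.4) is (2.1).

On the component $(c,c)$,
$$H(\gamma_{m'}\otimes\bar\gamma_m)=[2]N^{-1/2}\sum_s\psi_s(m')\overline{\psi_s(m)}\;\bar\beta_s\otimes\beta_s.$$
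Identify $\gamma_{m'}\otimes\bar\gamma_m$ with $e_{mm'}$, and $\bar\beta_s\otimes\beta_s$ with $f_s$. Then $H=L^*$ and $\bar R=I$, so (4.4) is the second identity of (2.2).
\medskip

\noindent{\it 5.2. Proof of Theorem 3.1.} Propositions 4.1 and 5.1 give a tensor functor $\cF:\cA_q\to\Hilb_J$. Assign to $a$, $b_s$, $c$ the types $0,1,2\in\Z/3$. Every edge raises the type by one, and $a$ is the only vertex of type $0$. Hence, if $u$ has degree zero, $\cF(u)_{aj}=0$ for $j\neq a$. It follows that
$$F_\Psi(u):=\cF(u)_{aa}$$
is an embedding of $\cA_q^0$.

If $u$ is a word of length $n$ in $v,\bar v$, (4.6) gives $\sum_j\dim\cF(u)_{aj}\,w_j=N^nw_a$. For words of degree zero this says that $\dim F_\Psi(u)=d(u)$. Since $\dim F_\Psi\leq d$ on each summand, equality holds on each summand, and $F_\Psi$ is of Kac type.

With the identifications used for the component $(a,a)$ above, the formulas of subsect.\ 4.3 give
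$$\begin{array}{lll}
F_\Psi(B_1)=\C^{N^2},&m_1(f_s\otimes f_t)=N^{1/2}\delta_{st}f_s,&\bar R=\eta,\\[2pt]
F_\Psi(B_2)=M_N(\C),&m_2(A\otimes B)=AB,&R=I,
\end{array}\qquad H=L.\eqno(5.1)$$
So $F_\Psi$ belongs to the class described in b).

Conversely, let $F$ belong to that class. The minimal projections of $F(B_1)$ are mutually orthogonal vectors; normalize them to unit vectors $f_s$. From $m_1m_1^*=N$ we get $m_1(f_s\otimes f_t)=N^{1/2}\delta_{st}f_s$, so the unit is $\bar R=N^{-1/2}\sum_sf_s$. Since $\|\bar R\|^2=N$, there are $N^2$ vectors $f_s$.

As $H$ is invertible, $F(B_2)=M_N(\C)$. Its inner product is $\Tr(\rho A^*B)$ for some positive invertible $\rho$. Here $\Tr\,\rho=\|R\|^2=N$ and $\Tr\,\rho^{-1}=m_2m_2^*=N$. Thus $\Tr(\rho+\rho^{-1}-2)=0$, and $\rho=I$.

Put $\Pi_s=N^{1/2}[2]^{-1}Hf_s$. Since $m_1^*f_s=N^{1/2}f_s\otimes f_s$, the last two identities in (4.5) give
$$\Pi_s^2=\Pi_s,\qquad\Tr\,\Pi_s=\langle R,\Pi_s\rangle=N^{1/2}\langle\bar R,f_s\rangle=1.$$
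By (4.4),
$$\Tr(\Pi_s^*\Pi_t)=\frac{1+N\delta_{st}}{N+1}.$$
An idempotent of trace one has rank one, and if its Hilbert--Schmidt norm is one it is selfadjoint. So $\Psi=(\Pi_s)$ is a SIC, and $F$ takes the generators of Lemma 4.2 to the operators (5.1). By that lemma, $F$ and $F_\Psi$ agree on words in $B_1,B_2$. Every irreducible of $\cA_q^0$ is contained in such a word, so $F$ is equivalent to $F_\Psi$.

Finally, an equivalence between $F_\Psi$ and $F_{\Psi'}$ gives unitary algebra automorphisms of $\C^{N^2}$ and of $M_N(\C)$ intertwining $L$ and $L'$. These are a permutation and a unitary conjugation, so $\Psi$ and $\Psi'$ are equivalent. Conversely, such a pair of automorphisms extends to an equivalence of functors, again by Lemma 4.2.
\medskip

\noindent{\it 5.3. Proof of Theorem 3.2.} By Lemma 4.2 and Woronowicz duality, the quantum group of $F_\Psi$ is the universal one with unitary representations $p$ on $\C^{N^2}$ and $p'$ on $M_N(\C)$ for which the five operators in (5.1) are intertwiners.

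The conditions on $m_1$ and $\eta$ say that $p$ is a magic unitary \cite{Banica}. The condition on $L$ says that $p'=LpL^{-1}$, so that $p'$ is the map $\beta$ in the definition of $G_\Psi$. This $p'$ is automatically unitary, because $L^*L=1+\eta\eta^*$ commutes with a magic unitary. It fixes $I$, because $L\eta=[2]I$. The only remaining condition is that on $m_2$, which says that $\beta$ is multiplicative.

\section{Embeddings of the whole category}

We now use subsect.\ 4.3 for the graph with one vertex and $N$ loops, for which $\Hilb_J$ is the category of Hilbert spaces.
\medskip

\noindent{\it Proof of Theorem 3.3.} Label the loops by $\Z/N$ and put $W(x,y,z)=[2]^{1/2}\psi(y-rx)$ if $x+y+z=0$, and $W=0$ otherwise. Note that $r^3=1$ and that $1+r=-r^2$ is invertible. If $x+y+z=0$, then
$$z-ry=r^2(y-rx).$$
Since $\psi$ is invariant under multiplication by $r$, $W$ is cyclically invariant.

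For distinct $x$ the functions $W(x,\cdot,\cdot)$ have disjoint supports, and each has squared norm $[2]$. This is (4.7).

Put $h_a(k)=\psi(k)\overline{\psi(k+(1+r)a)}$. Using the form $[2]^{1/2}\psi(z-ry)$ of $W$, formula (4.8) becomes
$$H(e_{z+a}\otimes\bar e_z)=[2]\sum_yh_a(z-ry)\;\bar e_{y-a}\otimes e_y.$$
Consider the orthogonal bases
$$\xi_{a,b}=\sum_z\omega^{bz}\,e_{z+a}\otimes\bar e_z,\qquad\xi'_{a,b}=\sum_y\omega^{by}\,\bar e_{y-a}\otimes e_y,$$
whose vectors all have squared norm $N$. Substituting $k=z-ry$ gives
$$H\xi_{a,b}=[2]\Big(\sum_k\omega^{bk}h_a(k)\Big)\,\xi'_{a,rb}.$$
By (2.3), the coefficient has modulus one unless $(a,b)=(0,0)$, when it equals $[2]$. Since $\xi_{0,0}=\bar R$ and $[2]^2=1+N$, this is (4.4).

Proposition 4.1 now gives an embedding $F$ of $\cA_q$ with $F(v)=\C^N$, taking the normalized quantum determinant to $T$. We have $\dim F(v^n)=N^n=d(v^n)$, so $F$ is of Kac type as in subsect.\ 5.2. Since the quantum determinant generates $\cA_q$, the quantum group of $F$ is the one in the statement. A suitable $\psi$ for $N=7$ is given in the appendix. In that case $q+q^{-1}=2\sqrt2$, that is, $q=\sqrt2-1$.
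\medskip

\noindent{\it Remark} The braiding of $\cA_q$ is carried to a multiple of $q-tt^*$. This operator is therefore a selfadjoint solution of the braid equation on $\C^N\otimes\C^N$, with eigenvalues $q$ and $-q^{-1}$.

\section{Property (T) and the Baum--Connes conjecture}

In this section $N\geq4$, so that $q<1$ and $1+[2]<N$.
\medskip

\noindent{\it 7.1. The spectral gap.} Let $G$ be defined by an embedding of Kac type of $\cA_q$. Let $u=(u_{ij})$ be its representation on $F(v)=\C^N$, and put $\chi=\sum_iu_{ii}$. The existence of a spectral gap also follows from \cite{Arano}. We give a direct estimate, in the spirit of \cite{CMS, VV}.
\medskip

\noindent{\bf 7.1. Proposition} {\sl The element $\chi\in C_u(G)$ is normal, and every $z$ in its spectrum satisfies
$$[2]\,|N\bar z-z^2|\leq N^2-|z|^2.$$
Hence $z^3=N^3$ or $|z|\leq1+[2]$.}\medskip

\noindent{\it Proof} Normality follows from $v\bar v\simeq\bar vv$. Since the embedding is of Kac type, we may take $R=\sum\bar e_i\otimes e_i$ and $\bar R=\sum e_i\otimes\bar e_i$, and the representation on $F(\bar v)$ is $(u_{ij}^*)$. As $t$ is an intertwiner with $t^*t=[2]$, we have $\Tr\big(tt^*(u\otimes u)\big)=[2]\chi^*$. By (4.8), this reads
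$$[2]\chi^*=\sum_{\kappa,\lambda}H_{\kappa\lambda}\,u_\kappa u_\lambda,$$
where $\kappa$ and $\lambda$ run over pairs of indices.

By (4.4) and (4.5), $H=[2]N^{-1}R\bar R^*+H_0$, where $\|H_0\|\leq1$, $H_0\bar R=0$ and $H_0^*R=0$. Put $y_{ij}=u_{ij}-\delta_{ij}\chi/N$. Then
$$[2]\Big(\chi^*-\frac{\chi^2}N\Big)=\sum_{\kappa,\lambda}(H_0)_{\kappa\lambda}\,y_\kappa y_\lambda,\qquad\sum_\kappa y_\kappa^*y_\kappa=\sum_\kappa y_\kappa y_\kappa^*=N-\frac{\chi^*\chi}N.$$
Extend evaluation at $z$ from $C^*(1,\chi)$ to a state of $C_u(G)$ and apply it to the first identity. The Cauchy--Schwarz inequality gives the stated estimate, which in particular implies $|z|\leq N$.

If $|z|=N$, then $z^2=N\bar z$, so $z^3=N^3$. If $|z|<N$, then
$$[2]\,|z|\,(N-|z|)\leq(N-|z|)(N+|z|),$$
so $|z|\leq N/([2]-1)=[2]+1$.
\medskip

Thus $N$ is an isolated point of the spectrum of $\chi$. Let $P\in C_u(G)$ be the corresponding spectral projection. For a unit vector $\xi$ in any representation,
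$$\sum_{i,j}\|u_{ij}\xi-\delta_{ij}\xi\|^2=2N-2\,\text{Re}\langle\xi,\chi\xi\rangle.$$
So $P$ acts as the projection onto the invariant vectors, and it is nonzero in every representation with almost invariant vectors. Hence $\hat G$ has property (T).
\medskip

\noindent{\it Proof of Theorem 3.5.} The counit takes the value $1$ on $P$, so the class of $P$ in $K_0(C_u(G))$ is nonzero. On the other hand,
$$h\big((\chi^*\chi)^n\big)=\dim(v^n,v^n)\leq9^n,$$
since the fusion rules are those of $SU(3)$. The image of $\chi$ in $C_r(G)$ therefore has norm at most $3$, and $P$ maps to zero.

So $C_u(G)\to C_r(G)$ is not injective on $K_0$. By 2.4 b), the strong Baum--Connes conjecture fails for $\hat G$. By 2.4 a), it fails for the dual of $SU_q(3)$. The last assertion follows from Theorem 3.3.
\medskip

\noindent{\it 7.2. Factoriality.} We shall use a theorem of Longo and Roberts \cite[Sect.\ 5]{LR}. In a tensor $C^*$--category with conjugates, irreducible unit and a unitary braiding, every object $X$ is amenable, so that $\dim(X^n,X^n)^{1/n}\to d(X)^2$.
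\medskip

\noindent{\bf 7.2. Proposition} {\sl If $G$ is defined by an embedding of Kac type of $\cA_q$ or $\cA_q^0$, then $L^\infty(G)$ is a $II_1$ factor.}\medskip

\noindent{\it Proof} The algebra is infinite dimensional and $h$ is a faithful trace. Suppose that the centre contains some $z\neq0$ with $h(z)=0$.

We first find such an element in $\cO(G)$. For a functional $\varphi$ on $\cO(G)$, consider the family of matrices $(\text{id}\otimes\varphi)(u^\lambda)$, where $u^\lambda$ runs over the irreducibles. The families arising from tracial functionals are closed under products, which correspond to convolution, and under pointwise limits. They are also closed under adjoints, which correspond to $\varphi\mapsto\overline{\varphi(S(\cdot)^*)}$, with $S$ the antipode.

Let $(A_\lambda)$ be the family of the tracial functional $h(z\,\cdot)$. It is nonzero, it vanishes at the trivial representation, and $\|A_\lambda\|\to0$ by the orthogonality relations. The spectral projection of $(A_\lambda^*A_\lambda)$ at its norm is therefore finitely supported, and it arises from a tracial functional. This functional is $h(y\,\cdot)$ for some nonzero $y\in\cO(G)$ with $h(y)=0$. Traciality means that $y$ is central.

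Let $X\subset\cO(G)$ be the span of the left legs of $\Delta(y)$. It is a nonzero finite dimensional representation of $G$ with no trivial component. As $\Delta(y)$ commutes with $\Delta(a)$ for all $a\in\cO(G)$, we have
$$(S(a_{(1)})\otimes1)\,\Delta(y)\,(a_{(2)}\otimes1)=(1\otimes a_{(1)})\,\Delta(y)\,(1\otimes S(a_{(2)})).$$
So $X$ is invariant under the adjoint action $x\mapsto S(a_{(1)})xa_{(2)}$. It is thus a Yetter--Drinfeld submodule of $\cO(G)$, and it is unitary for the inner product defined by $h$, since $h$ is a trace.

The finite dimensional unitary Yetter--Drinfeld modules form a tensor $C^*$--category with conjugates and a unitary braiding, in which $d(X)\geq\dim X$. Their arrows are in particular arrows of $\Rep(G)$. The theorem of Longo and Roberts then gives
$$\liminf_n\ \dim(X^n,X^n)^{1/n}\geq(\dim X)^2\qquad\text{in }\Rep(G).$$
On the other hand, let $X_0$ be the corresponding representation of $SU(3)$. The fusion rules give $\dim(X^n,X^n)\leq(\dim X_0)^{2n}$. Since $q<1$ and $X$ has no trivial component, $\dim X_0$ is strictly smaller than the intrinsic dimension of $X$ in $\Rep(G)$, which is $\dim X$. This is a contradiction.
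\medskip

\noindent{\it Proof of Theorem 3.4.} For $\cA_q$, the spectral estimate and property (T) for $\hat G$ were proved in subsect.\ 7.1. The category $\cA_q^0$ has property (T) by \cite{Arano} and \cite[Sect.\ 8]{PV}. For a quantum group $G$ of Kac type, $\Rep(G)$ has property (T) if and only if $\hat G$ does \cite[Sect.\ 6]{PV}. So $\hat G$ has property (T) in both cases. By Proposition 7.2, $L^\infty(G)$ is a $II_1$ factor, and by \cite{Fima} it then has property (T).

\section{Appendix}

We verify the hypotheses of Theorem 3.3 for $N=7$ and $r=2$. The vector is one of those found by Appleby \cite{Appleby}.

Put $s=\sqrt{1+\sqrt2}$ and $\alpha=-\sqrt2\,s$. As $s<2$, we may choose $\zeta$ of modulus one with $\zeta+\bar\zeta=s$. Define
$$(\phi(0),\dots,\phi(6))=(\alpha,\zeta,\zeta,\bar\zeta,\zeta,\bar\zeta,\bar\zeta).$$
Clearly $\phi(2k)=\phi(k)$.
\medskip

\noindent{\bf 8.1. Proposition} {\sl $\psi=\phi/\|\phi\|$ is a fiducial vector.}\medskip

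\noindent{\it Proof} By Fourier transformation in $b$, condition (2.3) is equivalent to
$$C(a,c):=\sum_k\phi(k)\,\overline{\phi(k+a)}\;\overline{\phi(k+c)}\,\phi(k+a+c)=\frac{\|\phi\|^4}8\,(\delta_{a,0}+\delta_{c,0}).$$
We have
$$C(c,a)=C(a,c),\qquad C(-a,c)=\overline{C(a,c)},\qquad C(2a,2c)=C(a,c).$$
The nonzero residues are $\pm1,\pm2,\pm4$, and $C(1,4)=C(2,1)$. So it suffices to compute $C(0,0)$, $C(1,0)$, $C(1,1)$ and $C(1,2)$.

Since $\alpha^2=2+2\sqrt2$, we have $\|\phi\|^4/8=(\alpha^2+6)^2/8=9+4\sqrt2$. As required,
$$C(1,0)=2\alpha^2+5=9+4\sqrt2,\qquad C(0,0)=\alpha^4+6=18+8\sqrt2.$$
Listing the terms for $k=0,\dots,6$, we find
\begin{align*}
C(1,1)&=\alpha\zeta^{-1}+\zeta^{-2}+\zeta^4+\zeta^{-4}+\zeta^2+\alpha\zeta+\alpha^2\\
&=s^4-3s^2+\alpha s+\alpha^2=s^2(s^2-1-\sqrt2)=0,\\
C(1,2)&=\alpha\zeta^{-3}+\zeta^2+1+\zeta^{-2}+\alpha\zeta^3+\alpha\zeta+\alpha\zeta^{-1}\\
&=\alpha s(s^2-2)+s^2-1=-\sqrt2\,(\sqrt2+1)(\sqrt2-1)+\sqrt2=0.
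\end{align*}

\begin{thebibliography}{99}

\bibitem{Appleby} D.M.\ Appleby: Symmetric informationally complete--positive operator valued measures and the extended Clifford group, {\it J.\ Math.\ Phys.} {\bf 46} (2005), 052107.

\bibitem{ACFW} M.\ Appleby, T.-Y.\ Chien, S.\ Flammia, S.\ Waldron: Constructing exact symmetric informationally complete measurements from numerical solutions, {\it J.\ Phys.\ A} {\bf 51} (2018), 165302.

\bibitem{AFK} M.\ Appleby, S.\ Flammia, G.\ Kopp: A constructive approach to Zauner's conjecture via the Stark conjectures, arXiv:2501.03970.

\bibitem{AFMY} M.\ Appleby, S.\ Flammia, G.\ McConnell, J.\ Yard: Generating ray class fields of real quadratic fields via complex equiangular lines, {\it Acta Arith.} {\bf 192} (2020), 211--233.

\bibitem{Arano} Y.\ Arano: Unitary spherical representations of Drinfeld doubles, {\it J.\ Reine Angew.\ Math.} {\bf 742} (2018), 157--186.

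\bibitem{ADC} Y.\ Arano, K.\ De Commer: Torsion-freeness for fusion rings and tensor $C^*$--categories, {\it J.\ Noncommut.\ Geom.} {\bf 13} (2019), 35--58.

\bibitem{Banica} T.\ Banica: Symmetries of a generic coaction, {\it Math.\ Ann.} {\bf 314} (1999), 763--780.

\bibitem{BDV} J.\ Bichon, A.\ De Rijdt, S.\ Vaes: Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups, {\it Comm.\ Math.\ Phys.} {\bf 262} (2006), 703--728.

\bibitem{Boca} F.\ Boca: Ergodic actions of compact matrix pseudogroups on $C^*$--algebras, {\it Ast\'erisque} {\bf 232} (1995), 93--109.

\bibitem{CMS} D.I.\ Cartwright, W.\ M\l otkowski, T.\ Steger: Property (T) and $\tilde A_2$ groups, {\it Ann.\ Inst.\ Fourier} {\bf 44} (1994), 213--248.

\bibitem{EP} D.E.\ Evans, M.\ Pugh: Ocneanu cells and Boltzmann weights for the $SU(3)$ $ADE$ graphs, {\it M\"unster J.\ Math.} {\bf 2} (2009), 95--142.

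\bibitem{Fima} P.\ Fima: Kazhdan's property T for discrete quantum groups, {\it Internat.\ J.\ Math.} {\bf 21} (2010), 47--65.

\bibitem{Goffeng} M.\ Goffeng: A remark on twists and the notion of torsion-free discrete quantum groups, {\it Algebr.\ Represent.\ Theory} {\bf 15} (2012), 109--124.

\bibitem{Gurevich} D.I.\ Gurevich: Algebraic aspects of the quantum Yang--Baxter equation, {\it Leningrad Math.\ J.} {\bf 2} (1991), 801--828.

\bibitem{HK} N.\ Higson, G.\ Kasparov: $E$--theory and $KK$--theory for groups which act properly and isometrically on Hilbert space, {\it Invent.\ Math.} {\bf 144} (2001), 23--74.

\bibitem{Jaeger} F.\ Jaeger: Strongly regular graphs and spin models for the Kauffman polynomial, {\it Geom.\ Dedicata} {\bf 44} (1992), 23--52.

\bibitem{CJ} C.\ Jones: Triangle presentations and tilting modules for $SL_n$, {\it J.\ Comb.\ Algebra} {\bf 5} (2021), 59--92.

\bibitem{K1} G.\ Kuperberg: Spiders for rank 2 Lie algebras, {\it Comm.\ Math.\ Phys.} {\bf 180} (1996), 109--151.

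\bibitem{K2} G.\ Kuperberg: Jaeger's Higman--Sims state model and the $B_2$ spider, {\it J.\ Algebra} {\bf 195} (1997), 487--500.

\bibitem{LR} R.\ Longo, J.E.\ Roberts: A theory of dimension, {\it $K$--Theory} {\bf 11} (1997), 103--159.

\bibitem{MN} R.\ Meyer, R.\ Nest: An analogue of the Baum--Connes isomorphism for coactions of compact groups, {\it Math.\ Scand.} {\bf 100} (2007), 301--316.

\bibitem{NT} S.\ Neshveyev, L.\ Tuset: {\it Compact quantum groups and their representation categories}, Soc.\ Math.\ France, Paris, 2013.

\bibitem{NY} S.\ Neshveyev, M.\ Yamashita: Categorically Morita equivalent compact quantum groups, {\it Doc.\ Math.} {\bf 23} (2018), 2165--2216.

\bibitem{Ocneanu} A.\ Ocneanu: The classification of subgroups of quantum $SU(N)$, {\it Contemp.\ Math.} {\bf 294} (2002), 133--159.

\bibitem{Ohn} C.\ Ohn: Quantum $SL(3,\C)$'s with classical representation theory, {\it J.\ Algebra} {\bf 213} (1999), 721--756.

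\bibitem{PR} C.\ Pinzari, J.E.\ Roberts: A theory of induction and classification of tensor $C^*$--categories, arXiv:0907.2459.

\bibitem{PR2} C.\ Pinzari, J.E.\ Roberts: A rigidity result for extensions of braided tensor $C^*$--categories derived from compact matrix quantum groups, arXiv:1007.4480.

\bibitem{PV} S.\ Popa, S.\ Vaes: Representation theory for subfactors, $\lambda$--lattices and $C^*$--tensor categories, {\it Comm.\ Math.\ Phys.} {\bf 340} (2015), 1239--1280.

\bibitem{RBSC} J.M.\ Renes, R.\ Blume-Kohout, A.J.\ Scott, C.M.\ Caves: Symmetric informationally complete quantum measurements, {\it J.\ Math.\ Phys.} {\bf 45} (2004), 2171--2180.

\bibitem{VV} S.\ Vaes, M.\ Valvekens: Property (T) discrete quantum groups and subfactors with triangle presentations, {\it Adv.\ Math.} {\bf 345} (2019), 382--428.

\bibitem{Voigt} C.\ Voigt: The Baum--Connes conjecture for free orthogonal quantum groups, {\it Adv.\ Math.} {\bf 227} (2011), 1873--1913.

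\bibitem{VY} C.\ Voigt, R.\ Yuncken: Equivariant Fredholm modules for the full quantum flag manifold of $SU_q(3)$, {\it Doc.\ Math.} {\bf 20} (2015), 433--490.

\bibitem{W} S.L.\ Woronowicz: Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups, {\it Invent.\ Math.} {\bf 93} (1988), 35--76.

\bibitem{Zauner} G.\ Zauner: Quantum designs: foundations of a noncommutative design theory, {\it Int.\ J.\ Quantum Inf.} {\bf 9} (2011), 445--507.

\end{thebibliography}

\end{document}
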